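\documentclass{amsart}

\title[The Largest Area of a Minimal Surface with Given Index]{On the Largest Area of a Minimal Surface with Given Morse Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks, linkcolor = blue, citecolor = blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\set}[1]{\{#1\}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\ind}{\mathrm{index}}
\newcommand{\genus}{\mathrm{genus}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
    Let $(M^3,g)$ be a bumpy closed orientable manifold with positive scalar curvature and no embedded projective plane. We prove a Weyl-type law: the largest area of a connected closed embedded two-sided minimal surface of Morse index at most $p$, divided by $p$, converges to the largest area of a stable minimal sphere. Every extremal sequence has sublinear genus and scars on the largest stable spheres. This determines the limit of the confined min-max surfaces of A. Song and Y. Li along the entire sequence. The proof rests on an asymptotic index inequality that holds in every closed orientable Riemannian three-manifold.
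\end{abstract}
\maketitle

\section{Introduction}

    Min-max theory produces minimal hypersurfaces whose area and Morse index are tied to each other. In a bumpy closed manifold $M^{n+1}$ $(3 \leq n+1 \leq 7)$, the work of X. Zhou \cite{Zhou}, Marques-Neves \cite{MN} and Liokumovich-Marques-Neves \cite{LMN} gives hypersurfaces of index $p$ and area comparable to $p^{1/(n+1)}$. These may be disconnected. Connected ones of large area were found by Chodosh-Mantoulidis \cite{CMant}, and Y. Li \cite{Li} showed that their indices can be made large at the same time.

    Li's proof exhibits a second rate of growth, based on A. Song's confined min-max theory \cite{Song}. Cut $M$ along finitely many (at least one) disjoint closed two-sided stable minimal hypersurfaces. We call the metric completion $N$ of one of the pieces a \textit{core} if its interior contains no further such hypersurface, and we let $A_N$ be the largest area of a component of $\partial N$.

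    \begin{theorem}[\cite{Li}, Theorem 5 and Section 3, Case 2]\label{thm:li}
        Let $N$ be a core of a bumpy closed manifold $(M^{n+1},g)$ $(3\leq n+1\leq 7)$. For each $p\geq 1$, the interior of $N$ contains a connected closed embedded two-sided minimal hypersurface $\Gamma_p$ with
        \begin{equation}
            \ind(\Gamma_p)=p\,,\qquad p A_N\leq \Area(\Gamma_p)\leq pA_N+Cp^{\frac1{n+1}}\,.
        \end{equation}
    \end{theorem}

    In the opposite direction, Chodosh-Ketover-Maximo \cite{CKM} proved that the index bounds the area in a three-manifold of positive scalar curvature (see also Carlotto \cite{Carlotto}). R. Caniato recently made the bound linear.

    \begin{theorem}[\cite{Caniato}, Theorems 1.1 and 1.3]\label{thm:caniato}
        A connected closed embedded two-sided minimal surface $\Gamma$ in a closed orientable $(M^3,g)$ satisfies $\genus(\Gamma)\leq C(\ind(\Gamma)+\Area(\Gamma))$, where $C=C(M,g)$. If the scalar curvature $R$ is positive, then also $\Area(\Gamma)\leq C(\ind(\Gamma)+1)$.
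    \end{theorem}

    These theorems give the same order of growth. However, Theorem \ref{thm:li} concerns one particular construction and does not describe the hypersurfaces it produces. So one may ask:\\

\noindent\textbf{Q}: \textit{Among all connected minimal surfaces of index $p$, how large can the area be, and what do the largest ones look like?}\\

    We answer both parts, as $p\to\infty$, in positive scalar curvature. Let $\mathcal A(p)$ be the supremum of the areas of connected closed embedded two-sided minimal surfaces of index at most $p$. Let $A_*$ be the supremum of the areas of embedded stable minimal spheres, with $A_*=0$ if there is none.

    \begin{theorem}[Main Theorem]\label{thm:main}
        Let $(M^3,g)$ be a closed orientable manifold with $R>0$ that contains no embedded projective plane. Then $\limsup_{p\to\infty}\mathcal A(p)/p\leq A_*$. If $g$ is bumpy, then
        \begin{equation}
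            \lim_{p\to\infty}\frac{\mathcal A(p)}{p}=A_*\,.
        \end{equation}
        Suppose moreover that $A_*>0$, and let $\Gamma_j$ be connected closed embedded two-sided minimal surfaces with $\Area(\Gamma_j)\to\infty$ and $\Area(\Gamma_j)/\ind(\Gamma_j)\to A_*$. Then $\genus(\Gamma_j)=o(\ind(\Gamma_j))$, and every varifold limit of $\Gamma_j/\Area(\Gamma_j)$ is a convex combination of the varifolds $S/A_*$, where $S$ ranges over the stable spheres of area $A_*$.
    \end{theorem}

    Thus the construction in Theorem \ref{thm:li} is asymptotically optimal among all minimal surfaces. The proof also identifies its limit in every core.

    \begin{theorem}\label{thm:scar}
        Let $(M^3,g)$ be bumpy and as in Theorem \ref{thm:main}, let $N$ be a core, and let $\Gamma_p$ be the surfaces of Theorem \ref{thm:li}. Then $\genus(\Gamma_p)=o(p)$, and every varifold limit of $\Gamma_p/\Area(\Gamma_p)$ is supported on the components of $\partial N$ of area $A_N$. If only one sphere $S$ occurs in this way, then
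        \begin{equation}
            \lim_{p\to\infty}\frac{\Gamma_p}{\Area(\Gamma_p)}=\frac{S}{\Area(S)}\,.
        \end{equation}
    \end{theorem}

    \begin{remark}
        Song-Zhou \cite{SZ} proved, for a generic metric, that each closed stable hypersurface is such a limit of \emph{some} sequence, with a quantitative rate. Theorem \ref{thm:scar} gives no rate, but it holds for every bumpy metric and along the whole min-max sequence. The conclusion on the genus contrasts with the surfaces realizing the volume spectrum, whose genus is comparable to $p$ \cite{Caniato}.
    \end{remark}

    Both theorems follow from an inequality that needs no assumption on the metric. The measure $\mu$ below is constructed in Section \ref{sec:limit}. It is a probability measure on germs of minimal surfaces, given locally by the area of the leaves times a transverse measure.

    \begin{theorem}\label{thm:general}
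        Let $\Gamma_j$ be connected closed embedded two-sided minimal surfaces in a closed orientable $(M^3,g)$, with $\Area(\Gamma_j)\to\infty$ and $\ind(\Gamma_j)\leq C\Area(\Gamma_j)$. Along a subsequence, $\Gamma_j/\Area(\Gamma_j)$ converges to the varifold of a measure $\mu$ whose leaves are complete, stable and without transverse self-crossings. If $K$ is the Gauss curvature of the leaves, then
        \begin{equation}\label{eqn:general}
            \liminf_{j\to\infty}\frac{\ind(\Gamma_j)-\frac13\genus(\Gamma_j)}{\Area(\Gamma_j)}\geq\frac1{4\pi}\int K\,d\mu\geq\frac1{8\pi}\int R\,d\mu\,.
        \end{equation}
    \end{theorem}

    \begin{remark}
        The argument is specific to dimension three. We do not obtain a bounded remainder in Theorem \ref{thm:main}, nor the order of growth of $\mathcal A(p)$ when $A_*=0$.
    \end{remark}

    The idea is that each spherical sheet of $\Gamma_j$ costs one unit of index. In Section \ref{sec:limit} we take a limit at a random point, in the manner of Benjamini-Schramm \cite{BS} (see also \cite{AB}), and show that its singularities are removable. This combines the arguments of Fiala-Hartman \cite{Hartman} and Pogorelov \cite{Pogorelov} with the sublinear separation of multi-valued graphs, an idea of Colding-Minicozzi \cite{CM}. The curvature lost in the limit is recorded by a branched cover of $S^2$. Its eigenvalues below $2$ can be counted by the method of A. Ros \cite{Ros} and Chodosh-Maximo \cite{CMax}; see \cite{EK,KNPP} for genus zero. That count is not stable under perturbation. The main point of Section \ref{sec:cover} is that enough of these eigenvalues stay a definite distance below $2$, however large the cover. Section \ref{sec:proof} concludes.\\

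\noindent\textbf{Notation:} Until Subsection \ref{sub:psc}, $\Gamma=\Gamma_j$ is a sequence as in Theorem \ref{thm:general}, with area $a$, genus $\gamma$, unit normal $\nu$ and second fundamental form $A$. We put $V=|A|^2+\mathrm{Ric}(\nu,\nu)$. Constants $C,c$ do not depend on $j$, and we pass to subsequences freely. By Theorem \ref{thm:caniato} and the Gauss-Bonnet theorem,
    \begin{equation}\label{eqn:total}
        \gamma+\int_\Gamma|A|^2\leq Ca\,.
    \end{equation}

\section{Limits of Minimal Surfaces with Linearly Bounded Index}\label{sec:limit}

    \subsection{The Regular Part and the Adjacent Sheet}

    For a finite set $Z\subset\Gamma$, let $\rho$ be the intrinsic distance to $Z$. Along each minimizing ray from $Z$, the Jacobian $J$ satisfies $J''=-KJ$, $J(0)=0$, $J'(0)=1$. Hence $J(r)\leq r+\int_0^r(r-t)K_-J\,dt$, and integration gives Fiala's inequality
    \begin{equation}\label{eqn:fiala}
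        \Area\set{\rho<\sigma}\leq \sigma^2\Big(\pi\,\#Z+\frac12\int_\Gamma K_-\Big)\,.
    \end{equation}

    \begin{lemma}\label{lem:sheet}
        Put $s=a^{-1/20}$. For large $j$ there are a finite set $Z\subset\Gamma$ and a function $w:\set{\rho\geq6s}\to(0,\infty]$ such that:
        \begin{enumerate}
            \item $\#Z\leq Ca$, $\rho\leq C$ and $|A|\leq2/\rho$;
            \item near any point where $w<s^2$, the function $w$ is smooth, and its normal graph has small slope and is contained in $\Gamma$;
            \item $\Area\set{w>s^{10}}=o(a)$.
        \end{enumerate}
    \end{lemma}

    \begin{proof}
        \textbf{Step 1.} By Choi-Schoen \cite{CS}, there are $\varepsilon_0,r_0>0$ such that $|A|(x)\leq1/r$ whenever $r\leq r_0$ and $\int_{B_r(x)}|A|^2\leq\varepsilon_0$, where the ball is intrinsic. Let $r(x)$ be the largest such $r$. Choose disjoint balls $B_{r(z)}(z)$ one at a time, always taking the smallest available radius, until no more can be added. Each ball has total curvature $\varepsilon_0$ or area at least $c$. By \eqref{eqn:total}, the set $Z_0$ of centers has at most $Ca$ points. The distance $\rho_0$ to $Z_0$ satisfies $\rho_0(x)\leq2r(x)$, so $|A|\leq2/\rho_0$.

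        \textbf{Step 2.} Each point with $\rho_0\geq s/4$ is the center of a disc of radius $cs$ in $\Gamma$ that is a graph of small slope over its tangent plane. On this disc $\rho_0$ varies by less than $s/4$. Suppose that the centers of two such discs are within $10s^2$ of each other in $M$. By embeddedness and the Harnack inequality, after decreasing $c$, either they lie in the same local sheet, or they are disjoint nearly parallel graphs whose separation varies by at most a factor of $2$.

        For $\sigma\in\set{s/2,s}$ and $\rho_0(x)\geq4s$, let $w_\sigma(x)$ be the first time $t>0$ at which $\exp_x(t\nu)$ lies in $\set{\rho_0\geq\sigma}$. Call this point $\pi_\sigma(x)$. We claim that no point of $M$ lies on three of the segments
        \begin{equation}
            \set{\exp_x(t\nu):0<t\leq\min(w_\sigma(x),4s^2)}\,.
        \end{equation}
        Otherwise two of them would have nearly the same direction. They cannot start on the same local sheet, where the normal exponential map is injective. So one would cross the disc of the other before reaching the common point, contrary to the definition of $w_\sigma$.

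        The claim gives $\Area\set{w_s>s^{10}}\leq Cs^{-10}=o(a)$. Together with \eqref{eqn:fiala}, it also shows that
        \begin{equation}
            B'=\set{x:\rho_0(x)\geq4s\,,\ w_{s/2}(x)\leq4s^2\,,\ \rho_0(\pi_{s/2}(x))\leq2s}
        \end{equation}
        has area at most $C\Area\set{\rho_0\leq2s}\leq Cas^2$.

        \textbf{Step 3.} Let $B$ be the set of $x$ with $\rho_0(x)\geq5s$, $w_s(x)\leq s^2$ and $\rho_0(\pi_s(x))=s$. Let $x\in B$, and let $x'$ be within distance $cs$ of $x$. By time $4s^2$, the segment from $x'$ meets the disc through $\pi_s(x)$ at a point where $s/2\leq\rho_0\leq2s$. It cannot meet $\set{\rho_0>2s}$ earlier, since the segment from $x$ would then meet $\set{\rho_0>s}$ before $\pi_s(x)$. Hence $x'\in B'$.

        It follows that a maximal $2cs$-separated subset $Z_1\subset B$ has at most $Ca$ points. Take $Z=Z_0\cup Z_1$ and $w=w_s$. A point with $\rho\geq6s$ is not in $B$. So if $w<s^2$ there, its segment first meets the closed set $\set{\rho_0\geq s}$ at an interior point, and transversally. This gives (2).
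    \end{proof}

    \subsection{The Limit Measure}

    Choose $x\in\Gamma$ uniformly at random. By \eqref{eqn:fiala}, the probability that $\rho(x)<\sigma$ is at most $C\sigma^2$. On $\set{\rho>\sigma}$, all derivatives of $A$ are bounded. Hence a subsequence of the pointed surfaces $(\Gamma\setminus Z,x)$ converges in distribution, smoothly on compact subsets of $\set{\rho>0}$. The limit is a random connected pointed surface $(L,x)$ with a two-sided minimal immersion $F:L\to M$ and a positive $1$-Lipschitz function $\rho$. A ball in $L$ is precompact if its radius is less than the value of $\rho$ at its center.

    By Lemma \ref{lem:sheet} and the Harnack inequality, $w/w(x)$ converges to a positive Jacobi field on $L$, as in \cite{Sharp}. We include its logarithmic gradient $Y$ in the limiting data. Thus
    \begin{equation}\label{eqn:riccati}
        \dv Y+|Y|^2+V=0\,,\qquad \rho|Y|+\rho^2|\nabla Y|\leq C\,.
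    \end{equation}

    The surface $L$ may wind infinitely often around a removable singularity of its image, so we pass to its maximal continuation. Give the set of germs of cooriented minimal surfaces in $M$ the sheaf topology, which is Hausdorff by unique continuation. Each component is an immersed minimal surface, which we call a \textit{leaf}. The immersion $F$ lifts to a local isometry from $L$ into a leaf $\hat L$. Let $\varrho$ be the distance in $\hat L$ to its metric boundary, with $\varrho=\infty$ if $\hat L$ is complete. Then $\varrho\geq\rho$.

    Let $\mu$ be the law of the germ at $x$, and write $\E$ for expectation. The varifolds $\Gamma/a$ converge to the law of the tangent plane at $x$. Moreover,
    \begin{equation}\label{eqn:small}
        \mu\set{\varrho<\sigma}\leq C\sigma^2\,,\qquad \E|A|^2<\infty\,.
    \end{equation}

    A geodesic of $\Gamma$ that meets $\set{\rho<\sigma}$ spends time at least $\sigma$ in $\set{\rho<2\sigma}$. By Liouville's theorem, a random geodesic of length $T$ does so with probability at most $C(T+1)\sigma$. So almost every geodesic of $L$ is defined for all time. The law of $(L,x)$, with a random unit vector at $x$, is invariant under the geodesic flow and under reversal of the vector. Since the Jacobian of the exponential map is symmetric in its endpoints, we get
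    \begin{equation}\label{eqn:mtp}
        \E\int_{\hat L}f(x,y)\,dy=\E\int_{\hat L}f(y,x)\,dy
    \end{equation}
    for Borel $f\geq0$ supported on pairs of nearby points. This says that $\mu$ is locally the product of area and an invariant transverse measure. Therefore \eqref{eqn:mtp} holds for all Borel $f\geq0$. The same is true on $L$.

    We use two standard consequences. An almost sure property holds, almost surely, at almost every point of the leaf. Also $\E\dv W=0$ for bounded Lipschitz vector fields $W$ that do not depend on the choice of base point.

    \begin{lemma}\label{lem:stable}
        If $\varphi$ is a bounded Borel function of the germ that is uniformly Lipschitz along the leaves, then
        \begin{equation}\label{eqn:stab}
            \E\,V\varphi^2\leq\E|\nabla\varphi|^2\,.
        \end{equation}
        Almost surely, $\hat L$ is stable and $|A|\leq C/\min(\varrho,1)$ on it. Almost surely, $\hat L$ has no transverse crossing with itself, nor with a given surface that is disjoint from all the $\Gamma_j$.
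    \end{lemma}

    \begin{proof}
        Let $\zeta$ be the logarithmic cutoff that vanishes for $\rho\leq\sigma^2$ and equals $1$ for $\rho\geq\sigma$. Then $\E|\nabla\zeta|^2\leq C/|\log\sigma|$. From $\E\dv(\varphi^2\zeta^2Y)=0$ and \eqref{eqn:riccati} we get $\E V\varphi^2\zeta^2\leq\E|\nabla(\varphi\zeta)|^2$. Letting $\sigma\to0$ gives \eqref{eqn:stab}.

        Suppose that $\hat L$ is unstable with positive probability. On a set of germs $x$ of positive measure, choose measurably a compactly supported function $\varphi_x$ on $\hat L$ with negative second variation. After shrinking this set, we may assume that the $\varphi_x$ are uniformly bounded and Lipschitz. We may also assume that their supports lie in connected sets containing $x$ of uniformly bounded size and geometry. Put $\varphi_x=0$ for all other $x$. The function $\Phi(y)=(\int_{\hat L}\varphi_x(y)^2dx)^{1/2}$ is bounded and Lipschitz, and by \eqref{eqn:mtp},
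        \begin{equation}
            \E(|\nabla\Phi|^2-V\Phi^2)\leq\E\int_{\hat L}(|\nabla\varphi_x|^2-V\varphi_x^2)<0\,.
        \end{equation}
        This contradicts \eqref{eqn:stab}. The curvature bound is then Schoen's estimate \cite{Schoen}.

        Finally, let $U\subset\hat L$ be the image of $L$. For almost every $y\in L$, almost every geodesic from $y$ stays in $L$. As $\hat L$ is connected, it follows that $U$ has full measure. Viewing a smooth curve in $\hat L$ from generic nearby points, we see that $U$ also contains almost every point of the curve. A transverse crossing of $\hat L$ takes place along a curve, so it would give a transverse crossing of $F(L)$. This is impossible, since $F$ is a smooth limit of the embeddings $\Gamma_j$.
    \end{proof}

    \subsection{Removal of Singularities}

    \begin{proposition}\label{prop:complete}
        Almost surely, $\hat L$ is complete.
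    \end{proposition}

    \begin{proof}
        The proof has three steps.\\

        \paragraph*{\textbf{Step 1}} We set up normal coordinates. Where it is finite, $\varrho$ is locally a constant plus the distance to a closed set. So it is locally semiconcave, and almost every point with $\varrho<\infty$ is interior to a unique minimizing ray from the metric boundary. Normal coordinates on each leaf, together with \eqref{eqn:mtp}, give
        \begin{equation}
            \mu|_{\set{\varrho<1}}=J(\xi,r)\,dr\,d\xi\,,\qquad 0<r<\tau(\xi)\leq1\,.
        \end{equation}
        Here $\xi$ labels the rays, $r=\varrho$, $J>0$ and $J''=-KJ$. The absolutely continuous part of $\Delta\varrho$ is $J'/J$, and its singular part is nonpositive.

        By \eqref{eqn:small}, $\iint|K|J<\infty$. So on almost every ray, $J$ and $J'$ have limits at $r=0$. By \eqref{eqn:small} and Fatou's lemma, $J(\xi,0)=0$. Writing $\theta(\xi)=J'(\xi,0)\geq0$, we have
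        \begin{equation}\label{eqn:J}
            J(r)=\theta r-\int_0^r(r-t)KJ\,dt\,,\qquad rJ'-J=-\int_0^rtKJ\,dt\,.
        \end{equation}

        \paragraph*{\textbf{Step 2}} We show that $\theta=0$ almost everywhere.

        The absolutely continuous part of $\Delta\log\varrho$ is $(rJ'-J)/(r^2J)$. By \eqref{eqn:J}, its $L^1(\mu)$-norm on $\set{\varrho<1}$ is at most $\E|K|$. Now test $\Delta\log\varrho$ against a cutoff $\psi(\varrho)$ supported in $[\sigma,1]$ and equal to $1$ on $[2\sigma,1/2]$. By \eqref{eqn:small}, the result $-\E(\psi'/\varrho)$ is bounded independently of $\sigma$. So the singular part, which has a sign, has finite mass on $\set{\varrho<1/2}$ as well. Thus the leafwise measure
        \begin{equation}
            m=|\Delta\log\varrho|+|A|^2\,dy
        \end{equation}
        has finite expected mass on $\set{\varrho<1/2}$.

        For $\Lambda>1$, let $\Omega_\Lambda(x)$ be the set of points joined to $x$ by a path of length less than $\Lambda\varrho(x)$ on which $\varrho(x)/\Lambda<\varrho<\Lambda\varrho(x)$. If $y\in\Omega_\Lambda(x)$, then $x\in\Omega_{\Lambda^2}(y)$. For small $\varrho(y)$, the latter set has area at most $C_\Lambda\varrho(y)^2$, by the curvature bound. So \eqref{eqn:mtp} shows that $\varrho(x)^{-2}m(\Omega_\Lambda(x))$ is $\mu$-integrable where $\varrho$ is small.

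        Suppose that $\theta>0$ on a set of rays of positive measure. Then there is such a ray $r\mapsto x_r$, in a leaf satisfying the conclusions of Lemma \ref{lem:stable}, with
        \begin{equation}
            \int_0m(\Omega_\Lambda(x_r))\,\frac{dr}r<\infty\quad\text{for every }\Lambda\,.
        \end{equation}
        Since $\Omega_\Lambda(x_r)\subset\Omega_{4\Lambda}(x_{r'})$ for $r/2\leq r'\leq r$, we get $m(\Omega_\Lambda(x_r))\to0$ as $r\to0$.

        Rescale $(\hat L,x_r)$ by $1/r$. Every subsequential limit is immersed in a plane. On it, $\log\varrho$ is harmonic and $|\nabla\varrho|=1$, so the Hessian of $\varrho^2/2$ is the identity. Hence $\varrho$ is the distance to a point of the plane, and the limit is a covering of the plane punctured at that point.

        Consequently, for small $r$, the leaf near $x_r$ is a multi-valued graph over an annulus. The modulus of the annulus and the number of turns tend to infinity as $r\to0$. Let $h$ be the separation between a sheet and the sheet reached after one turn, and let $h(r)$ be its absolute value at $x_r$. Then $h(r)=o(r)$. The function $h$ solves a linear elliptic equation which, after rescaling, converges to Laplace's equation. Since $\hat L$ has no transverse self-crossing, $h$ has a strict sign or vanishes identically.

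        Suppose that it has a strict sign. By the Harnack inequality, $|h|/h(r)$ subconverges to a positive harmonic function on the universal cover of the punctured plane. That cover is conformally $\mathbb C$, so the limit is constant. Thus $h(r/2)/h(r)\to1$, which contradicts $h(r)=o(r)$.

        So $h\equiv0$, and the graphs close up to annuli at all small scales. Their centers at scales $r$ and $r/2$ differ by $o(r)$. Their union is therefore a punctured minimal disc with density one at the puncture. It extends smoothly by Allard's theorem \cite{Allard}. The germ at the puncture then belongs to $\hat L$, contradicting $\varrho(x_r)\to0$.\\

        \paragraph*{\textbf{Step 3}} Put $v=\mu\set{\varrho<\sigma}$ and $\varphi=(\sigma-\varrho)_+$. Integrate the first formula of \eqref{eqn:J} with $\theta=0$, and use $K_-\leq\frac12|A|^2+C$ and \eqref{eqn:stab}. This gives
        \begin{equation}
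            v\leq\tfrac12\E K_-\varphi^2\leq\tfrac14\E V\varphi^2+C\sigma^2v\leq\big(\tfrac14+C\sigma^2\big)v\,.
        \end{equation}
        So $v=0$ for small $\sigma$. An incomplete leaf meets $\set{\varrho<\sigma}$ in a set of positive area, so almost every leaf is complete.
    \end{proof}

\section{Eigenvalues of Branched Covers of the Sphere}\label{sec:cover}

    A \textit{cover} is a branched cover $\phi:X\to S^2$, where $X$ is closed and possibly disconnected. We give $X$ the pulled-back metric and complex structure. Its genus is the sum of the genera of its components. A cover of degree $d$ and genus $\gamma$ has total ramification at most $2d+2\gamma$. We write $N_X(\lambda)$ for the number of Laplace eigenvalues less than $\lambda$, counting the eigenvalue $0$.

    \subsection{Holomorphic Vector Fields}

    Summing the heat kernel of $X$ over a fiber gives the heat kernel of $S^2$. Hence orthonormal eigenfunctions $f_i$ with eigenvalues at most $2$ satisfy
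    \begin{equation}\label{eqn:sup}
        \sum_if_i^2\leq C\,,\qquad\sum_i|\nabla f_i|^2\leq Cr^{-2}\,,
    \end{equation}
    with $C$ universal. The second bound follows from the first by interior estimates, and holds at distance at least $r\in(0,1]$ from the ramification points.

    Let $H$ be the real vector space of holomorphic sections of $\phi^*TS^2$, regarded as maps $\xi:X\to\mathbb R^3$. By Riemann-Roch, each component of degree $d$ and genus $\gamma$ contributes at least $4d+2-2\gamma$ to $\dim H$. Away from the ramification points, $\xi\in H$ satisfies
    \begin{equation}\label{eqn:xi}
        \Delta\xi+2\xi=-2(\dv\xi)\,\phi\,.
    \end{equation}
    This has three consequences. First, since $\xi\perp\phi$,
    \begin{equation}\label{eqn:zero}
        \int_X|D\xi|^2-2|\xi|^2=0\,.
    \end{equation}
    Second, if $\Delta\xi+2\xi=0$ on a connected open set, then $\xi$ is conformal and divergence free there. So it is a \textit{rotation} $e\times\phi$ with $e\in\mathbb R^3$. Third, $\Delta|\xi|^2\geq-4|\xi|^2$. Summing over fibers and applying the mean value inequality on $S^2$ gives, for each regular value $y$,
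    \begin{equation}\label{eqn:fiber}
        \sum_{x\in\phi^{-1}(y)}|\xi(x)|^2\leq C\|\xi\|_{L^2}^2\,.
    \end{equation}

    \begin{lemma}\label{lem:bounded}
        For each $D$ there is $\varepsilon>0$ such that every connected cover of degree $d\leq D$ and genus $\gamma$ satisfies $N_X(2-\varepsilon)\geq d-\frac23\gamma$.
    \end{lemma}

    \begin{proof}
        We first treat $\varepsilon=0$, following \cite{Ros}. Suppose that the three coordinates of $\xi\in H$ are orthogonal to all eigenfunctions with eigenvalue less than $2$. By \eqref{eqn:zero}, $\Delta\xi+2\xi=0$, so $\xi$ is a rotation. Therefore
        \begin{equation}
            3N_X(2)\geq(4d+2-2\gamma)-3\geq3d-2\gamma\,.
        \end{equation}
        By summation, $N_X(2)\geq d-\frac23\gamma$ for disconnected covers as well.

        Now suppose that the lemma fails along a sequence with $\varepsilon\to0$. The genus is then less than $3D/2$, so we may assume that $d$ and $\gamma$ are constant and that the branch values converge. Away from the limiting values, the covers converge to a cover $X_\infty$ of degree $d$ and genus at most $\gamma$. Points have zero capacity, so the eigenfunctions of $X_\infty$ with eigenvalue less than $2$ can be cut off and transplanted to the approximating covers. This is a contradiction.
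    \end{proof}

    \subsection{Coarsening a Cover}

    A \textit{grid} $G$ of mesh $\delta\leq1/16$ is the $1$-skeleton of a geodesic triangulation of $S^2$ with cells of diameter at most $\delta$. Constants $C_G$ depend only on $G$, up to rotation.

    Let $P$ be a compact subsurface with boundary of a closed oriented surface of genus $\gamma$. Let $\phi:P\to S^2$ be an orientation-preserving local diffeomorphism. In the pulled-back metric, let $4\pi d$ be the area of $P$ and $\ell$ the length of $\partial P$. Suppose that $\phi|_{\partial P}$ avoids the vertices of $G$ and crosses its edges transversally, $\beta$ times in all. Given a Lipschitz function $\chi:P\to[0,1]$ vanishing on $\partial P$, put
    \begin{equation}
        \mathfrak e=\beta+\ell+\int_P(|\nabla\chi|^2+1-\chi^2)\,.
    \end{equation}

    \begin{lemma}\label{lem:coarse}
        There is a cover $X_G$, of degree within $C_G\mathfrak e$ of $d$ and genus at most $\gamma+C_G\beta$, with the following property. For $\lambda\leq2$ and $0<\varepsilon\leq1/10$, there is a space of Lipschitz functions on $P$, vanishing on $\partial P$, with Rayleigh quotients at most $\lambda+6\varepsilon$ and dimension at least
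        \begin{equation}
            N_{X_G}(\lambda)-C\varepsilon^{-2}\Big(\frac{d+\gamma}{|\log\delta|}+C_G\mathfrak e\Big)\,.
        \end{equation}
        The cover $X_G$ is branched over at most one point in each cell. If $\beta=0$, its restriction over $G$ is $\phi^{-1}(G)$.
    \end{lemma}

    \begin{proof}
        \textbf{Step 1.} Delete the incomplete edges of $\phi^{-1}(G)$. By adding at most $C_G\beta$ vertices and edges, complete what remains to a covering graph of $G$. Fill each of its circles over the boundary of a cell with a disc, branched over the center of the cell. We call these discs \textit{faces}, and the result is $X_G$.

        The ribbon graph $\phi^{-1}(G)$ is embedded in a surface of genus $\gamma$, and each added edge raises the genus by at most one. This bounds the genus. The multiplicity function of $\phi$ has total variation at most $\ell$, and on $G$ it is within $\beta$ of the degree of $X_G$. This bounds the degree.

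        \textbf{Step 2.} For a closed cell $Q$, consider the components $T$ of $\phi^{-1}(Q)$ that meet $\phi^{-1}(\partial Q)$. Call $T$ \textit{plain} if $T\cap\phi^{-1}(\partial Q)$ is a single circle of degree one. In that case, call the corresponding face plain too. We claim that the other faces have total degree at most $C(d+\gamma)+C_G\mathfrak e$.

        Faces of degree greater than one are controlled by the total ramification of $X_G$, and at most $C_G\beta$ faces contain added edges. It remains to count the circles that share their component $T$ with another circle or arc. Form a bipartite graph whose vertices are the $T$ and the components of $\phi^{-1}(G)$, and whose edges are these circles and arcs. There are at most $C\beta$ arcs, and at most $\gamma$ of the circles can be removed without disconnecting a component of $P$. So this graph has first Betti number at most $\gamma+C\beta$. Since $\phi^{-1}(G)$ has at most $d+C_G\mathfrak e$ components, Euler's formula gives
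        \begin{equation}
            \sum_T(\mathrm{valence}(T)-1)\leq\gamma+d+C_G\mathfrak e\,.
        \end{equation}
        This proves the claim.

        \textbf{Step 3.} Mark the centers of the faces that are not plain. They include all ramification points. So their $r$-neighborhood has area at most $\pi r^2$ times their total degree. Let $\zeta$ be the logarithmic cutoff on $X_G$ that vanishes within distance $2\delta$ of the marked points and equals $1$ beyond distance $\sqrt\delta$. Then
        \begin{equation}\label{eqn:zeta}
            \int_{X_G}(|\nabla\zeta|^2+1-\zeta^2)\leq C\,\frac{d+\gamma}{|\log\delta|}+C_G\mathfrak e\,.
        \end{equation}

        There is a natural local isometry $\iota$ from the union of the plain components to the union of the plain faces. Its multiplicity $n$ equals $1$ on the boundary of each plain face and jumps only along $\iota(\partial P)$. So the integral of $|n-1|$ over the plain faces is at most $C\ell$.

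        Let $f$ lie in the span of the eigenfunctions of $X_G$ with eigenvalue less than $\lambda$. Put $\tilde f=\chi\cdot(\zeta f)\circ\iota$, extended by zero to $P$. Then
        \begin{equation}
            \int_P\tilde f^2\geq\int_{X_G}f^2-\mathcal E(f)\,,\qquad\int_P|\nabla\tilde f|^2\leq(1+\varepsilon)\int_{X_G}|\nabla f|^2+\mathcal E(f)\,.
        \end{equation}
        Here $\mathcal E$ is a nonnegative quadratic form. It is a sum of integrals of $f^2$ against $1-\zeta^2$, $1-\chi^2$, $\varepsilon^{-1}|\nabla\zeta|^2$ and $\varepsilon^{-1}|\nabla\chi|^2$, and of $f^2+|\nabla f|^2$ against $|n-1|$ on the support of $\zeta$. By \eqref{eqn:sup} and \eqref{eqn:zeta},
        \begin{equation}
            \operatorname{tr}\mathcal E\leq C\varepsilon^{-1}\Big(\frac{d+\gamma}{|\log\delta|}+C_G\mathfrak e\Big)\,.
        \end{equation}
        On a subspace of codimension at most $\varepsilon^{-1}\operatorname{tr}\mathcal E$, we have $\mathcal E(f)\leq\varepsilon\int f^2$. There the map $f\mapsto\tilde f$ is injective, and the Rayleigh quotient of $\tilde f$ is at most $(\lambda+3\varepsilon)/(1-\varepsilon)\leq\lambda+6\varepsilon$.
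    \end{proof}

    The lemma applies to a cover whose branch values avoid $G$. One removes small discs around the ramification points, so that $\beta=0$ and $\mathfrak e$ is as small as desired.

    \subsection{A Uniform Gap}

    \begin{proposition}\label{prop:gap}
        Let $X_j$ be covers of degree $d_j$ and genus $\gamma_j$, where $d_j+\gamma_j\leq Ca_j$ and $a_j\to\infty$. For each $\eta>0$ there is $\varepsilon>0$ such that, along a subsequence,
        \begin{equation}
            N_{X_j}(2-\varepsilon)\geq d_j-\tfrac23\gamma_j-\eta a_j\,.
        \end{equation}
    \end{proposition}

    \begin{proof}
        It suffices to prove this with $C\eta$ in place of $\eta$. Fix an integer $D\geq1/\eta$.\\

        \paragraph*{\textbf{Step 1}} We separate the small components from the large ones.

        Push the ramification divisor of $X_j$ forward to $S^2$ and divide by $a_j$. We may assume that these measures converge to a measure $b$. Take grids $G_1\subset G_2\subset\cdots$ with mesh tending to zero. After a generic rotation, they avoid all branch values and $b(G_k)=0$ for all $k$. Fix two adjacent vertices $y,y'$ of $G_1$.

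        Let $X_{j,k}$ be the coarsening of $X_j$ along $G_k$. It has degree $d_j$ and genus at most $\gamma_j$. Over each cell, its ramification is at most that of $X_j$.

        For $x\in\phi^{-1}(y)$, let $D_k(x)$ be the degree of the component of $\phi^{-1}(G_k)$ containing $x$. It is nondecreasing in $k$. We may assume that $a_j^{-1}\#\set{D_k\leq D}$ converges for each $k$. The limits decrease with $k$, so there is $l$ such that, for every $k>l$ and all large $j$,
        \begin{equation}\label{eqn:pigeon}
            \#\set{x\in\phi^{-1}(y):D_l(x)\leq D<D_k(x)}\leq\eta a_j\,.
        \end{equation}
        Lemma \ref{lem:bounded} applies to the components of $X_{j,k}$ of degree at most $D$. Let $X$ be the union of the other components, with degree $d$ and genus $\gamma$.\\

        \paragraph*{\textbf{Step 2}} We show that most points of $X$ are joined to many sheets by unramified tubes.

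        Given $x\in X$ over $z$, lift the shortest arc from $z$ to $y$, starting at $x$ and ending at $x_0$. There is $r=r(l,D)$ with the following property. If $D_l(x_0)>D$, then the ball of $r$ edges around $x_0$ in $\phi^{-1}(G_l)$ contains $D$ points over $y$ and $D$ points over $y'$.

        For small $\tau>0$, call $x$ \textit{good} if $D_l(x_0)>D$ and if the lifted arc and the edges of this ball have $\tau$-neighborhoods on which $\phi$ is an isometry.

        Over a disc in $S^2$, the number of sheets in ramified components is at most twice the ramification over that disc. Now $b(G_l)=0$, and $b$ gives no mass to the arc from $z$ to $y$ for almost every $z$. So we can fix $\tau$ such that, whenever the mesh of $G_k$ is less than $\tau$ and $j$ is large, the condition on the neighborhoods fails on a set of area at most $\eta a_j$. By \eqref{eqn:pigeon}, the points that are not good then have area at most $C\eta a_j$.\\

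        \paragraph*{\textbf{Step 3}} We count eigenvalues on $X$.

        Let $W\subset H$ consist of the $\xi$ whose coordinates are orthogonal to the eigenfunctions with eigenvalue less than $2-\varepsilon$. Then
        \begin{equation}\label{eqn:W}
            3N_X(2-\varepsilon)\geq4d-2\gamma-\dim W\,.
        \end{equation}
        Let $\xi\in W$ have $L^2$-norm $1$, with spectral decomposition $\xi=\sum\xi_\lambda$. By \eqref{eqn:zero}, $\sum(\lambda-2)\|\xi_\lambda\|^2=0$, while $\lambda-2\geq-\varepsilon$ in every term. Hence $\sum|\lambda-2|\,\|\xi_\lambda\|^2\leq2\varepsilon$, and
        \begin{equation}
            \|\Delta\xi+2\xi\|_{H^{-1}}\leq C\sqrt\varepsilon\,.
        \end{equation}
        Holomorphic sections with bounded $L^2$-norm form a normal family. So on any unramified disc of radius $\tau$, the section $\xi$ is uniformly close to a rotation on the concentric disc of half the radius, with an error that tends to zero with $\varepsilon$.

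        Let $x$ be good. It is joined to the $2D$ points of Step 2 by chains of overlapping such discs, of length bounded in terms of $l,D,\tau$. Choose $\varepsilon$ small in terms of $l,D,\tau$. Then there is a single $e\in\mathbb R^3$ with $|\xi-e\times\phi|\leq1/D$ at $x$ and at all these points. Apply \eqref{eqn:fiber} over $y$ and over $y'$. Since $|e\times y|^2+|e\times y'|^2\geq c|e|^2$, we get $D|e|^2\leq C$. Thus $|\xi(x)|^2\leq C/D$.

        At the remaining points, $|\xi|^2\leq C$ by \eqref{eqn:fiber}. For an orthonormal basis $\set{\xi_i}$ of $W$ we therefore have
        \begin{equation}
            \dim W=\int_X\sum_i|\xi_i|^2\leq2\int_X\sup_{\xi\in W,\,\|\xi\|=1}|\xi(x)|^2\,dx\leq C\eta a_j\,.
        \end{equation}

        Combine this with \eqref{eqn:W} and Lemma \ref{lem:bounded}. For every large $k$, and all $j$ large depending on $k$,
        \begin{equation}
            N_{X_{j,k}}(2-\varepsilon)\geq d_j-\tfrac23\gamma_j-C\eta a_j\,,
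        \end{equation}
        where $\varepsilon$ \emph{does not depend on} $k$. Finally, apply Lemma \ref{lem:coarse} with $\varepsilon/20$ in place of $\varepsilon$, taking $k$ so large that the loss in dimension is at most $\eta a_j$. This gives the required bound for $N_{X_j}(2-\varepsilon/2)$.
    \end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

    \subsection{Proof of Theorem \ref{thm:general}}

    The assertions about $\mu$ were proved in Section \ref{sec:limit}. By the Gauss equation, $V=\frac12(R+|A|^2)-K$. So \eqref{eqn:stab} with $\varphi=1$ gives $\E K\geq\frac12\E R$, which is the second inequality in \eqref{eqn:general}. We prove the first.\\

    \paragraph*{\textbf{Step 1}} We isolate the region of high curvature.

    Since $|A|$ converges in distribution, we can choose $t_j\to\infty$ so slowly that
    \begin{equation}\label{eqn:slow}
        \frac1a\int_{\set{|A|\leq t}}|A|^2\longrightarrow\E|A|^2\quad\text{uniformly for }t\in[t_j,t_j^3]\,.
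    \end{equation}
    We also need, for $t\geq1$ and $\Lambda\geq1$, the estimate
    \begin{equation}\label{eqn:log}
        \int_{\set{t<|A|<e^\Lambda t}}|\nabla\log|A||^2\leq C\Lambda a\,.
    \end{equation}
    To prove it, let $\Phi$ be the Hopf differential, whose norm is a constant multiple of $|A|$. Where $\Phi\neq0$, write $\nabla\Phi=(d\log|A|+i\alpha)\Phi$. The real $1$-form $\alpha$ satisfies $|d\alpha|=2|K|$. The Codazzi equation gives $|\bar\partial\Phi|\leq C$, that is, $*d\log|A|=\pm\alpha+O(|A|^{-1})$. Put $\psi=\min(\log_+(|A|/t),\Lambda)$. Then
    \begin{equation}
        \int|\nabla\psi|^2=\int d\psi\wedge*d\log|A|\leq2\int\psi|K|+C\int|\nabla\psi|\,,
    \end{equation}
    and \eqref{eqn:log} follows from \eqref{eqn:total}.

    By \eqref{eqn:slow}, \eqref{eqn:log} and the Cauchy-Schwarz inequality, the integral of $|A|\,|\nabla\log|A||$ over $\set{t_j<|A|<et_j}$ is $o(a)$. The coarea formula then gives a regular value $t\in[t_j,et_j]$ of $|A|$ such that $P=\set{|A|\geq t}$ satisfies $\int_{\partial P}|A|=o(a)$. Put
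    \begin{equation}
        \chi=\min\Big(1,\frac{\log(|A|/t)}{\log t_j}\Big)\quad\text{on }P\,.
    \end{equation}
    By \eqref{eqn:log} and \eqref{eqn:slow}, both $\int_P|\nabla\chi|^2$ and $\int_P|A|^2(1-\chi^2)$ are $o(a)$.\\

    \paragraph*{\textbf{Step 2}} We compare $P$ with a cover.

    The manifold $M$ is parallelizable. In a fixed orthonormal frame, $\nu$ is a map $\Gamma\to S^2$ whose differential differs from the shape operator by a bounded amount. On $P$ it is therefore a local diffeomorphism, which preserves orientation for a suitable choice of orientations. The pulled-back metric is $(1+o(1))\frac12|A|^2$ times the induced one.

    Let $4\pi d$ be the area of $P$ in the pulled-back metric. By the Gauss equation, \eqref{eqn:slow} and the Gauss-Bonnet theorem, $4\pi(1-\gamma)=a\E K-4\pi d+o(a)$. That is,
    \begin{equation}\label{eqn:degree}
        d=\gamma+\frac a{4\pi}\E K+o(a)\,.
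    \end{equation}

    By Step 1, $\ell=o(a)$. By Crofton's formula, any grid $G$ can be rotated so that it is transverse to $\nu(\partial P)$ and $\beta\leq C_G\ell$. Take grids whose mesh tends to zero so slowly that $C_G\mathfrak e=o(a)$. Lemma \ref{lem:coarse} gives covers $X_j$ of degree $d+o(a)$ and genus at most $\gamma+o(a)$.

    Fix $\eta>0$, and apply Proposition \ref{prop:gap} followed by Lemma \ref{lem:coarse}. Along a subsequence, we obtain $\varepsilon>0$ and a space of functions supported in $P$, of dimension at least $d-\frac23\gamma-2\eta a$, whose Rayleigh quotients in the pulled-back metric are at most $2-\varepsilon$. In the induced metric, these functions satisfy
    \begin{equation}
        \int_\Gamma|\nabla f|^2\leq\Big(1-\frac\varepsilon2+o(1)\Big)\int_\Gamma|A|^2f^2\,.
    \end{equation}
    On $P$ we have $V=(1+o(1))|A|^2$, so the second variation is negative definite on this space for large $j$. By \eqref{eqn:degree},
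    \begin{equation}
        \ind(\Gamma)\geq\frac13\gamma+\frac a{4\pi}\E K-3\eta a\,.
    \end{equation}
    The argument applies to any subsequence and any $\eta$, which proves \eqref{eqn:general}. \qed

    \subsection{Positive Scalar Curvature}\label{sub:psc}

    Let $M$ be as in Theorem \ref{thm:main}. By Schoen-Yau \cite{SY} and Gromov-Lawson \cite{GL}, a complete two-sided stable minimal surface in $M$ is a sphere, of area at most $8\pi/\min R$. The leaves of $\mu$ have no transverse self-crossing, so by the maximum principle each of them covers an embedded surface. As $M$ contains no projective plane, each leaf is an embedded stable sphere.

    By \eqref{eqn:mtp} and the Gauss-Bonnet theorem, $\E K=\E\big(4\pi/\Area(\hat L)\big)$. So \eqref{eqn:general} becomes
    \begin{equation}\label{eqn:sheets}
        \liminf_{j\to\infty}\frac{\ind(\Gamma_j)-\frac13\genus(\Gamma_j)}{\Area(\Gamma_j)}\geq\E\,\frac1{\Area(\hat L)}\,.
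    \end{equation}

    \begin{proof}[Proof of Theorem \ref{thm:main}]
        Suppose that $\limsup\mathcal A(p)/p>A_*$. Then there are $A'>A_*$ and surfaces $\Gamma_j$ with $\Area(\Gamma_j)\to\infty$ and $\ind(\Gamma_j)\leq\Area(\Gamma_j)/A'$. Theorem \ref{thm:general} applies to them. In particular, a stable sphere exists and $A_*>0$. Now \eqref{eqn:sheets} gives $1/A'\geq1/A_*$, a contradiction. This proves the upper bound for every metric.

        Let $g$ be bumpy. The stable spheres have bounded area and curvature and are nondegenerate, so there are finitely many of them. For the lower bound, there are two cases.\\

        \paragraph*{\textbf{Case 1}} There is no stable sphere. Then $A_*=0$ and nothing remains to be proved.\\

        \paragraph*{\textbf{Case 2}} There is a stable sphere $S_*$ of area $A_*>0$. Cut $M$ along $S_*$ and keep one piece. Whenever the piece has a stable sphere in its interior, cut along that sphere, and keep a piece whose boundary contains $S_*$. This ends with a core $N$ for which $A_N=A_*$. By Theorem \ref{thm:li}, $\mathcal A(p)\geq pA_*$ for every $p$.\\

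        Finally, let $\Gamma_j$ be an extremal sequence. Along any subsequence as in Theorem \ref{thm:general}, \eqref{eqn:sheets} gives
        \begin{equation}\label{eqn:equality}
            \frac1{A_*}-\frac13\limsup_{j\to\infty}\frac{\genus(\Gamma_j)}{\Area(\Gamma_j)}\geq\E\,\frac1{\Area(\hat L)}\geq\frac1{A_*}\,.
        \end{equation}
        So the genus is $o(\Area(\Gamma_j))$, and almost every leaf has area $A_*$. By \eqref{eqn:mtp}, the measure $\mu$ is a multiple of area on each of these finitely many spheres. This is the asserted form of the limit.
    \end{proof}

    \begin{proof}[Proof of Theorem \ref{thm:scar}]
        Apply Theorem \ref{thm:general} to any subsequence of $\Gamma_p$. The leaves lie in the closure of the piece defining $N$. By Lemma \ref{lem:stable}, they do not cross its boundary transversally. So, by the maximum principle, each leaf is a boundary sphere or lies in the interior. The interior of a core contains no stable sphere, so every leaf is a boundary sphere and has area at most $A_N$.

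        Since $\Area(\Gamma_p)/p\to A_N$, the chain of inequalities \eqref{eqn:equality} holds with $A_N$ in place of $A_*$. The conclusion follows as above.
    \end{proof}

\end{document}
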